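\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}
\newcommand{\M}{\mathbf M}\newcommand{\bR}{\mathbf R}

\title{The growth rate in the Erd\H{o}s discrepancy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

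\begin{abstract}
For a sequence $f$ of unit vectors in a Hilbert space, let $D_f(N)$ be the supremum of $\|f(d)+\dots+f(nd)\|$ over all $n\le N$ and all $d$. Tao showed that $D_f$ is unbounded, and conjectured that its slowest possible order of growth is $\sqrt{\log N}$. We prove that
$$\limsup_{N\to\infty} D_f(N)/\sqrt{\log N}>0$$
for every $f$. When $f$ takes values in $\{-1,+1\}$, or in the unit circle, we prove that $D_f(N)>(\log N)^{1-\eps}$ infinitely often, which is best possible apart from the $\eps$.

The main step is an inverse theorem. If the partial sums of a unimodular completely multiplicative function have mean square $O((\log x)^{2-\eps})$, then the function approaches a modulated Dirichlet character on the primes at a polynomial rate. This is deduced from a dispersion estimate for shifted bilinear sums.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a function from $\N=\{1,2,\dots\}$ to the unit sphere of a real or complex Hilbert space, and put
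$$D_f(N):=\sup_{n\le N,\ d\in\N}\Big\|\sum_{j=1}^n f(jd)\Big\|.$$
Answering a question of Erd\H{o}s \cite{erdos}, Tao \cite{tao} proved that $D_f(N)\to\infty$. He conjectured that the order $\sqrt{\log N}$, attained by Example \ref{ex} below, is the slowest possible. He also asked whether a scalar sequence can have discrepancy growing significantly more slowly than $\log N$. We prove the following two results.

\begin{theorem}[Vector-valued case]\label{vec}
For every sequence $f$ of unit vectors,
$$\limsup_{N\to\infty}\frac{D_f(N)}{\sqrt{\log N}}>0.$$
\end{theorem}

\begin{theorem}[Scalar case]\label{scal}
Let $f$ take values in $\{-1,+1\}$, or more generally in the unit circle $S^1$, and let $\eps>0$. Then $D_f(N)>(\log N)^{1-\eps}$ for infinitely many $N$.
\end{theorem}

For a completely multiplicative sequence the parameter $d$ plays no role, and we obtain

\begin{corollary}\label{cm}
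If $g\colon\N\to S^1$ is completely multiplicative and $\eps>0$, then $|\sum_{j\le n}g(j)|>(\log n)^{1-\eps}$ for infinitely many $n$.
\end{corollary}

\begin{example}[Sharpness]\label{ex}
Let $\chi_3$ be the non-principal character modulo $3$, and write $n=3^am$ with $3\nmid m$. The completely multiplicative sequence $f(n)=\chi_3(m)$ has $D_f(N)\asymp\log N$; see \cite{bcc}. If $e_0,e_1,\dots$ are orthonormal, the sequence $f(n)=\chi_3(m)e_a$ has $D_f(N)\asymp\sqrt{\log N}$; see \cite[Example 1.5]{tao}. So Theorem \ref{vec} is sharp up to a constant, and the exponent $1$ in Theorem \ref{scal} and Corollary \ref{cm} cannot be increased.
\end{example}

McNamara \cite{mcn} made Tao's argument quantitative, obtaining a lower bound of the shape $(\log\log N)^{1/484-o(1)}$. Klurman, Mangerel, Pohoata and Ter\"av\"ainen \cite{kmpt} proved the bound $\Omega(\log x)$ for the partial sums of unimodular completely multiplicative functions that agree with a modulated character at all but finitely many primes. They record the belief that no completely multiplicative sequence of signs grows more slowly. Corollary \ref{cm} confirms this up to the $\eps$.

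Tao's proof depends on his estimate \cite{tao2} for two-point correlations of multiplicative functions. Stronger estimates have since been found by Helfgott and Radziwi\l\l\ \cite{hr}, Pilatte \cite{pil} and OpenAI \cite{o1}, and Lichtman \cite{lich} has obtained a saving of $(\log x)^{1-\eps}$ for the M\"obius function. A saving of $(\log x)^{\theta}$, inserted into the van der Corput argument of \cite{tao}, detects sums of size about $(\log x)^{\theta/2}$. For Theorem \ref{vec} one thus needs in effect $\theta>1$, and for Theorem \ref{scal} one needs $\theta=2-\eps$, in both cases for arbitrary $g$. A second difficulty is that the growth in Example \ref{ex} comes from moduli as large as a power of $N$, so that a qualitative resemblance between $g$ and a character is not enough. The following result deals with both points. Here and below $G(n):=\sum_{j\le n}g(j)$.

\begin{theorem}[Inverse theorem for small partial sums]\label{inv}
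For every $0<\eta<1$ there is $0<c<1$ with the following property. Let $g\colon\N\to S^1$ be completely multiplicative, and suppose that
\begin{equation}\label{small}
\frac1x\sum_{n\le 3x}|G(n)|^2\le(\log x)^{2-\eta}
\end{equation}
for $x=\exp(2^k)$ and all large integers $k$. Then there are a primitive Dirichlet character $\chi$ and a real number $t$ such that
\begin{equation}\label{close}
\sum_p\frac{|g(p)-\chi(p)p^{it}|^2}{p^{1-c}}<\infty .
\end{equation}
\end{theorem}

From this we shall deduce the next statement, which plainly implies Theorems \ref{vec} and \ref{scal}.

\begin{proposition}\label{final}
Let $f$ be a sequence of unit vectors with $D_f(N)\ll(\log N)^{1-\eta}$ for some $0<\eta<1$ and all large $N$. Then $D_f(N)\gg_f\sqrt{\log N}$ for all large $N$. If $f$ took values in $S^1$, we would have $D_f(N)\gg_f\log N$.
\end{proposition}

Section \ref{red} contains the reduction to multiplicative functions. Sections \ref{disp} and \ref{minor} prove a dispersion estimate for the equation $ab+h=pdu$. The framework there comes from OpenAI's work on shifted primes \cite{o2,o3}, as developed by L\"u, Wang and Wu \cite{lww} and Lichtman \cite{lich}; see also \cite{anon}. From this framework we take the passage to a determinant equation, the padding by a common factor built from small primes, the removal of Diophantine exceptional vectors, and the treatment of the minor arcs by factoring $e(\theta\det)$. We depart from it by treating only one prime at each vertex as random. This allows a matrix moment inequality to replace the enumeration of closed walks, and the proof given here is complete in itself. Section \ref{apply} proves Theorem \ref{inv}. The major arcs are handled there by duality, as the coefficients we need have no cancellation of their own. Section \ref{bccsec} proves Proposition \ref{final}.

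\begin{remark}
As in the examples of \cite{tao}, the difference $d$ is unrestricted in $D_f(N)$, and $f$ is one fixed infinite sequence. Apart from Corollary \ref{cm}, we prove nothing about the variant in which $nd\le N$. We are also unable to remove the $\eps$ from Theorem \ref{scal}. It arises from the integers with no prime factor in a long range, which we discard.
\end{remark}

\subsection{Notation and standard estimates}
We use $\ll$, $\asymp$, $O(\cdot)$ and $o(\cdot)$ in the usual way. We write $e(\theta)=e^{2\pi i\theta}$, $\omega(n)$ for the number of distinct prime factors of $n$, and $*$ for Dirichlet convolution. The letter $p$ denotes a prime. Norms of matrices are operator norms. Throughout, $x$ is large and $L:=\log x$.

Besides the upper bound sieve, we use the following known results.

\smallskip
\noindent(MV) \cite[Chapter 6]{mont}. One has $\int_{-T}^T|\sum_{n\le N}c_nn^{it}|^2dt\ll(T+N)\sum|c_n|^2$.

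\smallskip
\noindent(LV) \cite[Lemma 8]{mr}. If $|c_p|\le1$, then a $1$-separated set of $t\in[-T,T]$ on which $|\sum_{P<p\le2P}c_pp^{-1+it}|\ge1/V$ has $\ll V^2T^{2(\log V+\log\log T)/\log P}$ elements.

\smallskip
\noindent(HM) \cite[Chapter 8]{mont}. Let $\mathcal R$ be a set of pairs $(t,\psi)$ with $|t|\le T$ and $\psi$ primitive of conductor at most $q_0$, in which the $t$ belonging to any one $\psi$ are $1$-separated. Then for $T\ge2$,
$$\sum_{\mathcal R}\Big|\sum_{N<n\le2N}c_n\psi(n)n^{it}\Big|^2\ll(N+|\mathcal R|q_0T^{1/2})(\log Nq_0T)^{O(1)}\sum|c_n|^2 .$$

\noindent(PNT) Fix $B>0$. If $\exp(L^{3/4})\le X\le x$, $|t|\le x^B$ and $\chi$ has modulus at most $L^B$, then
$$\sum_{p\le X}\chi(p)p^{it}\log p=1_{\chi\text{ principal}}\frac{X^{1+it}}{1+it}+O_B(XL^{-B}).$$
This is the usual consequence of the Vinogradov--Korobov zero-free region \cite[\S9.5]{mont2} and Siegel's theorem.

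\smallskip
\noindent(Ros) \cite[Theorem A.1]{cgt}. If $X_i$ are independent positive semidefinite random $n\times n$ matrices with $\|X_i\|\le\lambda$, and $k\ge2\log(n+2)$, then $(\E\|\sum X_i\|^k)^{1/k}\ll\|\sum\E X_i\|+k\lambda$.

\section{Reduction to multiplicative functions}\label{red}

The completely multiplicative functions $g\colon\N\to S^1$ form a compact group $\mathcal M$, the dual of the multiplicative group $\Q_{>0}$. We regard $G(n)$ as a function on $\mathcal M$. Given a probability measure $\nu$ on $\mathcal M$, let $\cC$ be the closed convex hull in $L^2(\nu)$ of the functions $g\mapsto zg(r)$, where $z\in S^1$ and $r\in\Q_{>0}$. The set $\cC$ is closed under products, complex conjugation and almost everywhere limits.

The first assertion below is the Fourier reduction of the Polymath5 project \cite[\S2]{tao}. The second keeps track of the supremum norm, which that reduction discards.

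\begin{lemma}\label{corr}
For any sequence $f$ of unit vectors there is a Borel probability measure $\nu$ on $\mathcal M$ with $\|G(n)\|_{L^2(\nu)}\le D_f(n)$ for all $n$. If $f$ takes values in $S^1$, there are also a probability space $(\Omega,\mu)$ and a linear isometry $I\colon L^2(\nu)\to L^2(\mu)$ such that $\|IG(n)\|_\infty\le D_f(n)$ and
\begin{equation}\label{contr}
\|I(m\phi)\|_\infty\le\|I\phi\|_\infty,\qquad\|I(m\phi)\|_1\le\|I\phi\|_1\qquad(m\in\cC,\ \phi\in L^2(\nu)).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that the Hilbert space is complex. Let $d$ be a uniformly random divisor of $(k!)^k$, and give $f$ an arbitrary unit value at non-integers. For fixed $r\in\Q_{>0}$, the laws of $d$ and $rd$ differ by $o(1)$ in total variation as $k\to\infty$. Hence, along a subsequence, $\E\langle f(rd),f(sd)\rangle\to\rho(r/s)$ for all $r,s\in\Q_{>0}$, where $\rho$ is positive definite and $\rho(1)=1$. By Bochner's theorem $\rho(r)=\int g(r)\,d\nu$ for some probability measure $\nu$. Then $\|G(n)\|_2^2=\lim\E\|\sum_{j\le n}f(jd)\|^2\le D_f(n)^2$.

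In the scalar case, pass to a further subsequence along which the law of $(f(rd))_r$ converges weakly to a measure $\mu$ on $\Omega=(S^1)^{\Q_{>0}}$. This measure is invariant under dilation of the index $r$. Sending $g(r)$ to the $r$-th coordinate function defines an isometry $I$, and $|IG(n)|\le D_f(n)$ on the support of $\mu$. Multiplication by $g(r)$ corresponds under $I$ to a measure-preserving dilation. This gives \eqref{contr} for $m=zg(r)$, and the general case follows by taking convex combinations and limits.
\end{proof}

\section{A dispersion estimate}\label{disp}

Fix $0<\eps\le1/10$, and set
$$r:=\lceil2000/\eps\rceil,\qquad y:=L^{\eps/10},\qquad Z:=y^r,\qquad Q:=Z^{10},\qquad P:=Q^{C_0},$$
where $C_0$ is any sufficiently large constant. These quantities are all powers of $L$, and $Z\ge L^{200}$. Implied constants may depend on $\eps$ and $C_0$, but \emph{the exponents in $Q^{O(1)}$ are absolute}.

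Let $\cP$ be the set of primes in $(P,2P]$. Let $\cD$ be the set of products of $r$ distinct primes from $(y,2y]$, so that $d\asymp Z$ for $d\in\cD$. Call a measurable set $\cT\subset\R$ \emph{sparse} if it can be covered by $O(x^{1/100})$ intervals of unit length, with an absolute implied constant.

\begin{proposition}[Dispersion estimate]\label{var}
There is an absolute constant $C_1$ such that the following holds. Let $\exp(L^\eps)\le A\le x^{1/100}$, and let $h$ be an integer with $0<|h|\le L^2$. Let $\alpha_a,\gamma_p,\gamma'_d$ be bounded by $1$, with $\alpha$ supported on primes in $(A,2A]$. Let $\beta$ be supported on $[x/4A,4x/A]$ and satisfy
\begin{equation}\label{b1}
\sup_b|\beta_b|\le P^{1/4},\qquad\sum_b|\beta_b|^4\le Lx/A .
\end{equation}
Suppose that for every $q\le Q^2$, every class $c\ (q)$ and every sparse $\cT\subset[-xQ^4,xQ^4]$,
\begin{equation}\label{b2}
\int_{\cT}\Big|\sum_{b\equiv c\,(q)}\beta_bb^{it}\Big|^2dt\le Q^{-C_1}(x/A)^2 .
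\end{equation}
Then
\begin{equation}\label{varb}
\sum_{u\in\N}\Big|\sum_{p\in\cP}\sum_{d\in\cD}\gamma_p\gamma'_d\,(\alpha*\beta)(pdu-h)\Big|^2\ll xPZ^{4/5}.
\end{equation}
\end{proposition}

The trivial bound is $xPZ$, up to a small power of $L$. We begin the proof by expanding the square.

Put $m:=|\alpha|*|\beta|$, which is supported on $[x/4,8x]$. Since $\omega(n)\ll L$ there, \eqref{b1} gives $\sum m(n)^4\ll L^4x$ and $\sum m(n)^2\ll L^2x$. For each $(p,d)$, there are $O(PZ^{1/2})$ pairs $(p',d')$ with $p'=p$ or $(d,d')>Z^{1/2}$. These contribute
$$\ll PZ^{1/2}\sum_n m(n-h)^2\omega(n)^{r+1}\ll xPZ^{1/2}L^3$$
to \eqref{varb}, which is acceptable. For a function $K$ on $\Z$, define
$$\cI(K):=\sum_{\substack{p\ne p'\\(d,d')\le Z^{1/2}}}\gamma_p\gamma'_d\overline{\gamma_{p'}\gamma'_{d'}}\sum_{a,b,a',b'}\alpha_a\beta_b\overline{\alpha_{a'}\beta_{b'}}\,1_{d|ab+h}\,K(\Delta),$$
where $\Delta:=p'd'(ab+h)-pd(a'b'+h)$. When $\Delta=0$ and $p\neq p'$, the condition $p\mid ab+h$ is automatic. So the remaining terms of \eqref{varb} sum to $\cI(K_0)$, where $K_0(\Delta):=1_{\Delta=0}$.

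Put $R:=P/Q^2$. Fix a smooth $\varphi$ supported on $[-1,1]$ with integral $1$, and define the major arc kernel
$$K_1(\Delta):=\frac1R\varphi\Big(\frac\Delta R\Big)\sum_{q\le Q}c_q(\Delta),$$
where $c_q$ is the Ramanujan sum. Note that $K_1\ll Q^2/R$. Proposition \ref{var} follows from the next two lemmas.

\begin{lemma}[Major arcs]\label{maj}
If $C_1$ is large enough, then $\cI(K_1)\ll xP$.
\end{lemma}

\begin{lemma}[Minor arcs]\label{min}
One has $\cI(K_0-K_1)\ll xPZ^{3/4}L^3$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{maj}]
Given $p,p',d,d'$, the condition $|\Delta|\le R$ makes each of $n=ab$ and $n'=a'b'$ determine the other. So restoring the terms $p=p'$ costs $\ll PZ^2(Q^2/R)L^2x\ll xP$.

Fix $d,d',q$, and the classes of $p,p',a,b,a',b'$ modulo $qd$. There are $Q^{O(1)}$ choices, and for each of them $1_{d|ab+h}c_q(\Delta)$ is a constant of size at most $Q$. We must therefore bound
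\begin{equation}\label{piece}
\frac1R\sum_{p,p',n,n'}\gamma_p\overline{\gamma_{p'}}\,m_1(n)\overline{m_2(n')}\,\varphi(\Delta/R),
\end{equation}
where $p,p'$ lie in fixed classes, and $m_1,m_2$ are convolutions of restrictions of $\alpha$ and $\beta$ to classes. In the variables
$$\xi_0=x\log\frac{p'd'n}{pdn'},\qquad\xi_1=\log\frac{n'}x,\qquad\xi_2=\log\frac pP,\qquad\xi_3=\log\frac{p'}P,$$
we have
$$\Delta/R=Q^2\big(de^{\xi_1+\xi_2}x(e^{\xi_0/x}-1)+h(d'e^{\xi_3}-de^{\xi_2})\big).$$
After inserting fixed smooth cutoffs in $\xi_1,\xi_2,\xi_3$, the factor $\varphi(\Delta/R)$ becomes a function $\Phi(\xi)$ supported where $\xi_0\ll L^2$. Its derivatives of order $j$ are $O_j(Q^{3j})$, so $\hat\Phi(\tau)\ll_jL^2(1+|\tau|/Q^3)^{-j}$. By Fourier inversion, \eqref{piece} is
$$\ll\frac PR\int_{\R^4}|\hat\Phi(\tau)|\,|\Gamma(x\tau_0+\tau_3)|\,|M_1(x\tau_0)|\,|M_2(x\tau_0-\tau_1)|\,d\tau ,$$
where $\Gamma(t)=\sum\overline{\gamma_{p'}}p'^{it}$ and $M_i(t)=\sum m_i(n)n^{it}$, and the sum over $p$ has been bounded by $P$.

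Apply Cauchy--Schwarz and (MV) in $\tau_0$. The region $|\tau|>Q^4$, split dyadically, contributes $O_B(xPQ^{-B})$ for every $B$. The rest contributes
$$\ll Q^{O(1)}\sup_{\tau_3}\Big(\int_{|t|\le xQ^4}|\Gamma(t+\tau_3)|^2|M_1(t)|^2dt\Big)^{1/2}.$$
Let $\cT$ be the set of $t$ in this range with $|\Gamma(t+\tau_3)|>P^{0.999}$. By (LV), and since $P\ge L^{1000}$, it is covered by $x^{0.005}$ unit intervals, and so is sparse. Outside $\cT$ we use (MV). On $\cT$ we bound $\Gamma$ by $P$ and the $\alpha$-factor of $M_1$ by $2A$, and we use \eqref{b2}. The result is $\ll Q^{O(1)}xP(P^{-0.001}+Q^{-C_1/2})$, which suffices.
\end{proof}

\section{The minor arcs}\label{minor}

In this section we prove Lemma \ref{min}. We write $\cI(K)$ as a bilinear form in the pairs $(a,pb')$ and $(a',p'b)$. We first forget that the second coordinates are divisible by $p$ and $p'$, and bound the resulting matrix by Fourier analysis. We then show that restoring these conditions acts like passing to a random principal submatrix.

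Put $K:=K_0-K_1$ and $U:=L^2PZ$.

\subsection{Exceptional pairs}
Let $a\in(A,2A]$ be prime and $B\in\Z$. Call $(a,B)$ \emph{good} if there are no integers $n,t$ with
$$0<n\le Q^2A/P,\qquad|t|\le Q^2,\qquad nB\equiv t\ (a).$$
In particular $a\nmid B$ for a good pair. For each $a$, only $O(Q^4A/P)$ classes $B\ (a)$ are not good.

The terms of $\cI(K)$ in which $(a,pb')$ is not good contribute $O(xP)$. To see this, fix $a,p,p',d,d'$, in $O(AP^2Z^2)$ ways, and fix $\Delta$ with $|\Delta|\le R$. Then
\begin{equation}\label{deteq}
p'd'ab-pda'b'=\Delta+h(pd-p'd'),
\end{equation}
and the right side is $O(U)$, hence smaller than $a$ in absolute value.

If $a\nmid b'$, the class of $b'$ modulo $a$ determines $a'$, and then \eqref{deteq} determines $b'$ modulo $p'$. So there are $O(Q^4x/AP^2)$ solutions, and we sum over $\Delta$ using $\sum|K(\Delta)|\ll Q^2$.

If $a\mid b'$, the right side of \eqref{deteq} must vanish. This leaves a single value of $\Delta$, which is non-zero, so that $K(\Delta)\ll Q^4/P$. For each $a'$ we have $ap'\mid b'$, so there are $O(x/AP)$ solutions.

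By \eqref{b1}, the total contribution is $\ll xZ^2Q^6P^{1/2}\ll xP$. The same argument applies to $(a',p'b)$. We may thus assume that both pairs are good.

\begin{lemma}\label{lat}
Let $(a,B)$ be good, let $d\in\cD$, and let $C\ge1$ be fixed. There is a basis of $\Z^2$ in which every integer point of
$$\mathcal B:=\{z\in\R^2:|z_1|\le2A,\ |az_2-dBz_1|\le CU\}$$
has coordinates $|n_1|\le N_1$, $|n_2|\le N_2$, where $N_1N_2\ll U$ and $N_1,N_2\ge Q$.
\end{lemma}

\begin{proof}
The area of $\mathcal B$ is $\asymp U$. Let $\lambda_1\le\lambda_2$ be its successive minima. If $\lambda_1\le Q/U$, there is a non-zero integer point with $|z_1|\le2AQ/U$ and $|az_2-dBz_1|\le CQ$. Here $z_1\ne0$, as $a>CQ$, and $n=d|z_1|$ contradicts goodness. So $\lambda_1>Q/U$. Minkowski's second theorem gives $\lambda_1\lambda_2\asymp1/U$, whence $1/\lambda_2\gg Q$. A reduced basis now works, with $N_i\asymp1/\lambda_i$.
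\end{proof}

\subsection{The matrix}
Let $W$ be the product of the primes in $(y,2y]$, and $\pi_0$ their number. Put $W_1:=W^{\pi_0+1}=\exp(O(y^2))$. A \emph{state} is a tuple $v=(s,a,B,p)$ with $s\mid W^{\pi_0}$, $(a,B)$ good and $p\in\cP$. It is \emph{active} if $p\mid B$. Define
$$\M(v,v'):=1_{p\ne p'}\sum_{s_0,d,d'}\gamma'_d\overline{\gamma'_{d'}}\,1_{d|aB'+hp'}\,K(\Delta),\qquad\Delta:=d'(aB'+hp')-d(a'B+hp),$$
where the sum is over $s_0\mid W^{\pi_0-1}$ and $d,d'\in\cD$ with
$$s=s_0d,\qquad s'=s_0d',\qquad(d,d')\le Z^{1/2}.$$
On active states put $\phi(v):=\gamma_p\alpha_a\overline{\beta_{B/p}}$, and put $\phi(v):=0$ on the others. Each term of $\cI(K)$ with both pairs good occurs once for each $s_0$ in the sum
\begin{equation}\label{form}
\sum_{v,v'}\phi(v)\M(v,v')\overline{\phi(v')}.
\end{equation}
There are $\pi_0^{\pi_0}$ values of $s_0$, and $(\pi_0+1)^{\pi_0}\le3\pi_0^{\pi_0}$ values of $s$. In particular $\|\phi\|_2^2\ll\pi_0^{\pi_0}xPL^{1/2}$. It suffices to show that \eqref{form} is
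\begin{equation}\label{goal}
\ll Z^{3/4}L^{5/2}\|\phi\|_2^2+x .
\end{equation}

The \emph{slope} of $v$ is $\sigma(v):=sB/a$. For any term of $\M(v,v')$ with $K(\Delta)\neq0$,
\begin{equation}\label{slope}
\frac{aa'}{s_0}(\sigma(v')-\sigma(v))=d'aB'-da'B=\Delta+h(pd-p'd')\ll U .
\end{equation}
For $p\in\cP$ and $c\in\Z/p\Z$, let the \emph{block} $V_{p,c}$ consist of the states with last entry $p$ and $\sigma(v)\equiv c\ (p)$. The active states are those in the blocks $V_{p,0}$. The letters $\Pi,\Pi'$ denote coordinate projections onto blocks.

\begin{lemma}\label{norms}
One has
$$\|\M\|\ll P,\qquad\|\M\Pi\|+\|\Pi\M\|\ll P^{1/2}Z^{3/4}L^2,\qquad\|\Pi'\M\Pi\|\ll Z^{1/2}.$$
\end{lemma}

\begin{proof}
We start with the first bound. Deleting the entries with $p=p'$ from a matrix at most doubles its norm, so we may ignore the factor $1_{p\ne p'}$. Fix $d,d'$ and the class of $a$ modulo $d$, in $O(Z^3)$ ways. The divisibility condition then depends on $v'$ alone, and the matrix is a direct sum over $s_0$. So it is enough to bound by $O(P/Z^3)$ the norm of the kernel
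$$K(\det(z,z')-hpd+hp'd'),\qquad z=(a,dB),\quad z'=(a',d'B'),$$
indexed by $(z,p)$ and $(z',p')$.

Sort the vectors by the ratio of their second coordinate to their first, into intervals whose length is a large multiple of $U/A^2$. By \eqref{slope}, only equal or adjacent intervals interact, so it suffices to treat one such pair of intervals. All the vectors involved then lie in a single body $\mathcal B$ as in Lemma \ref{lat}.

Write $K(\Delta)=\int_0^1\hat K(\theta)e(\theta\Delta)d\theta$. Cauchy--Schwarz, and Parseval's identity in $p$ and in $p'$, bound the norm by $\sup_\theta|\hat K(\theta)|\|T_\theta\|$, where $T_\theta$ has entries $e(\theta\det(z,z'))$. In the basis of Lemma \ref{lat} we have $\det(z,z')=\pm(n_1n_2'-n_2n_1')$. So $T_\theta$ is a submatrix of a tensor product of two matrices with entries $e(\pm\theta nn')$, $|n|\le N_1$, $|n'|\le N_2$. Schur's test for their Gram matrices gives
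$$\|T_\theta\|\ll\sum_{|n|\le2N_1}\min(N_2,\|n\theta\|_{\R/\Z}^{-1})\ll U .$$

Choose a reduced fraction $b/q$ with $q\le P/Q$ and $|\theta-b/q|\le Q/qP$. If $q>Q$, the last sum is $\ll(N_1/q+1)(N_2+q\log q)\ll U(\log P)/Q$. By Poisson summation,
$$\hat K(\theta)=1-\sum_{\substack{b'/q'\in\Q\ \text{reduced}\\q'\le Q}}\hat\varphi\big(R(\theta-b'/q')\big).$$
The fractions here are $Q^{-2}$-separated. So $\hat K\ll1$ always, and if $q\le Q$ then $\hat K(\theta)\ll RQ/P=1/Q$. In both cases $|\hat K(\theta)|\|T_\theta\|\ll U(\log P)/Q\ll P/Z^3$, as required.

For the other two bounds, split $\M=\M_0-\M_1$ according to $K=K_0-K_1$. We claim that the sums of the absolute values of the entries in a row obey the following bounds, and likewise for columns:
$$\begin{array}{c|cc}&\text{whole row}&\text{part in one block}\\\hline \M_0&O(PZL^4)&O(Z^{1/2})\\ \M_1&O(PQ^3)&O(Q^5/P).\end{array}$$
Schur's test, applied to $\M_0$ and $\M_1$ separately, then finishes the proof. When $\Delta=0$, the condition $d\mid aB'+hp'$ is equivalent to $d'\mid a'B+hp$. For $\M_1$ we shall not use this condition. So rows and columns are symmetric, and we fix a row $v$.

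\emph{Whole row of $\M_0$.} Fix $d,d'$. The point $z'=(a',d'B')$ lies in $\mathcal B$ and determines $p'$. The congruence $a'B\equiv-hp\ (d')$ has at most $|h|$ solutions $a'$ modulo $d'$, since if it is soluble then $(B,d')$ divides $h$. So $z'$ lies in at most $L^2$ cosets of $d'\Z^2$. By Lemma \ref{lat}, each coset contains $O(U/Z^2)$ points of $\mathcal B$. Summing over $d,d'$ gives $O(L^2U)$.

\emph{One block for $\M_0$.} By \eqref{slope}, $\sigma(v')-\sigma(v)\equiv shp/aa'\ (p')$, and $p'\nmid shp$. So the block of $v'$ determines $a'$ modulo $p'$. Take two terms $(d_i,d_i',v_i')$, $i=1,2$, from the same block, and write $a_1'-a_2'=p'n_0$ with $|n_0|\le A/P$. Reducing the two equations $\Delta=0$ modulo $a$ and eliminating $p$, we find
$$d_1d_2n_0B\equiv h(d_1'd_2-d_2'd_1)\ (a).$$
As $(a,B)$ is good, $n_0=0$, and hence $d_1'/d_1=d_2'/d_2$. This ratio and $a'$ determine $v'$. At most $Z^{1/2}$ pairs $(d,d')$ have a given ratio, because $(d,d')\le Z^{1/2}$.

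\emph{The matrix $\M_1$.} Fix $d,d'$. By \eqref{slope}, the reduced fractions $B'/a'$ lie in an interval of length $O(L^2P/A^2)$. They are $1/4A^2$-separated, so there are $O(L^2P)$ of them. For each, there are $O(R)$ values of $p'$ with $|\Delta|\le R$. Within one block the fractions are congruent modulo $p'$, hence $P/4A^2$-separated, so there are only $O(L^2)$ of them. Multiplying by the bound $Q^2/R$ for $K_1$, and by $Z^2$ for the choice of $d,d'$, gives the claim.
\end{proof}

\subsection{Restoring divisibility}
The next lemma is a block version of known bounds for random submatrices; compare \cite{tropp}.

\begin{lemma}\label{rand}
Let $\M'$ be the restriction of $\M$ to a set of $n$ states, and let $k\ge2\log(n+2)$. Choose $c_p\in\Z/p\Z$ independently and uniformly, and let $\bR$ be the projection onto $\bigcup_pV_{p,c_p}$. Then
$$(\E\|\bR\M'\bR\|^{2k})^{1/2k}\ll k^{1/2}Z^{3/4}L^2+kZ^{1/2}.$$
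\end{lemma}

\begin{proof}
Write $[X]:=(\E\|X\|^{2k})^{1/2k}$. Split $\cP$ at random into two parts, with corresponding projections $\bR_1,\bR_2$. As $\M'$ vanishes when $p=p'$, the matrix $\bR\M'\bR$ is four times the average of $\bR_1\M'\bR_2$ over splittings. So we may fix the splitting, and then $\bR_1$ and $\bR_2$ are independent.

For a fixed matrix $X$, the product $X\bR_iX^*$ is a sum over $p$ of independent positive semidefinite matrices, and its mean is at most $XX^*/P$. Thus (Ros) gives
$$[X\bR_i]\ll P^{-1/2}\|X\|+k^{1/2}\max_\Pi\|X\Pi\|,$$
and similarly on the left. Apply this first to $\bR_2$ with $X=\bR_1\M'$, and then to $\bR_1$. Moving the maximum over the at most $n$ non-empty blocks outside the expectation costs a factor $n^{1/2k}\ll1$. We get
$$[\bR_1\M'\bR_2]\ll\frac{\|\M'\|}P+\Big(\frac kP\Big)^{1/2}\max_\Pi(\|\M'\Pi\|+\|\Pi\M'\|)+k\max_{\Pi,\Pi'}\|\Pi'\M'\Pi\| .$$
Now use Lemma \ref{norms}.
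\end{proof}

Choose $\varrho\asymp W_1U/A^2$ so that $1/\varrho$ is an integer; this is possible because $A\ge\exp(L^\eps)$. By \eqref{slope}, $\M(v,v')=0$ unless $|\sigma(v)-\sigma(v')|<\varrho$. For $i\in\Z$, let $\M^{(i)}$ be the restriction of $\M$ to the states with slope in $[(i-1)\varrho,(i+2)\varrho)$, and let $\M^{(i)}_{\rm act}$ be its restriction to active states. By the spacing of the fractions $B/a$, the dimension $n$ of $\M^{(i)}$ is at most $\exp(O(y^2))$.

The map $B\mapsto B+aW_1/s$ is a permutation of the states. It preserves $\Delta$ and the condition $d\mid aB'+hp'$, hence preserves $\M$, and it adds $W_1$ to each slope. Consequently $\M_{\rm act}^{(i+jW_1/\varrho)}$ is a copy of the restriction of $\M^{(i)}$ to the blocks with $c_p\equiv-jW_1\ (p)$.

Take $k:=\lceil y^3\rceil$, and let $j$ be uniform on $0\le j<J_0:=\lfloor x^{1/2}\rfloor$. If $X$ denotes the restriction just described, then $\operatorname{tr}(XX^*)^k$ is a sum of at most $n^{2k}$ terms. Each is a coefficient of size $O(Z^2)^{2k}$, multiplied by the indicator of a system of congruences on $j$. By the Chinese remainder theorem, the mean of this indicator is within $O(1/J_0)$ of its mean for independent $c_p$. The total error is $\exp(O(y^5))/J_0\le1$.

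Lemma \ref{rand} and Markov's inequality now show that
\begin{equation}\label{win}
\|\M_{\rm act}^{(i+jW_1/\varrho)}\|\ll Z^{3/4}L^{5/2}
\end{equation}
for all but a proportion $e^{-k}$ of these $j$.

Split \eqref{form} according to the interval $[i\varrho,(i+1)\varrho)$ containing $\sigma(v)$. The indices $i$ for which the bound \eqref{win} holds contribute $\ll Z^{3/4}L^{5/2}\|\phi\|_2^2$, by Cauchy--Schwarz. The slopes on the support of $\phi$ lie in $[0,8W_1Px/A^2]$, an interval longer than $J_0W_1$. So the relevant indices can be covered by disjoint progressions $\{i+jW_1/\varrho:0\le j<J_0\}$ of total size $O(W_1Px)$. The exceptional indices therefore contribute
$$\ll e^{-k}W_1Px\cdot n^2Z^2P^{1/2}\ll x .$$
This proves \eqref{goal}, and with it Lemma \ref{min} and Proposition \ref{var}.

\section{Applying the dispersion estimate}\label{apply}

We now prove Theorem \ref{inv}. Take $\eps:=\eta/10$ and keep the parameters of Section \ref{disp}. Let $\cA$ be the set of primes in $(\exp(L^\eps),x^{1/100}]$. Let $C$ be a large constant depending only on $\eta$. For a finitely supported function $\kappa$ on $\N$, write
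$$\hat\kappa(\chi,t):=\sum_n\kappa(n)\chi(n)n^{-1+it},\qquad\langle\kappa,g\rangle:=\sum_n\frac{\kappa(n)\overline{g(n)}}n .$$
Both expressions are multiplicative under Dirichlet convolution in $\kappa$.

Given a fixed integer $J$, call $\kappa$ \emph{admissible} if $|\kappa|\le(\log L)^J$ and $\kappa$ is supported on integers $n\le x^{1/20}$ that are products of at most $J$ primes, all exceeding $L^C$. Call $\kappa$ \emph{uniform} if $|\hat\kappa(\chi,t)|\le L^{-C}$ whenever $\chi$ has modulus at most $L^C$ and $|t|\le x^2$.

\begin{proposition}\label{test}
Suppose that \eqref{small} holds for some $x$ that is large in terms of $\eta$ and $J$. If $\kappa$ is admissible and uniform, then $|\langle\kappa,g\rangle|\le L^{-\eps}$.
\end{proposition}

It is important that $C$ does not depend on $J$. The constant $C_0$ and the implied constants may do so.

We test $g$ against a function built from $\kappa$. For a fixed smooth real function $w$ supported on $[1,2]$, put
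$$F_0:=(g1_\cD)*(g1_\cP)*(g1_\cA)*\kappa*(g1_{[x^{0.9},2x]}),\qquad F(n):=w(n/x)F_0(n).$$
We have
\begin{equation}\label{Fb}
F_0(n)\ll(\log L)^J(1+\omega(n))^{r+J+2},
\end{equation}
and the same bound holds for any convolution of some of the five factors. So each fixed moment of such a convolution, averaged over $n\le X$ with $X\le x^2$, is $O(L^{o(1)})$.

\begin{lemma}[Bilinear estimate]\label{bil}
If $\kappa$ is admissible and uniform, and $A,\alpha,h$ are as in Proposition \ref{var}, then
$$\sum_b\Big|\sum_a\alpha_aF(ab+h)\Big|^2\ll xAL^{-19}.$$
\end{lemma}

\begin{proof}
Define $\beta$ by $\overline{\beta_b}:=A^{-1}\sum_a\alpha_aF(ab+h)$. By \eqref{Fb}, and H\"older's inequality for the fourth moment, $\beta$ satisfies \eqref{b1} if $C_0$ is large.

We next check \eqref{b2}. As $a\nmid qh$,
$$\sum_{b\equiv c\,(q)}\overline{\beta_b}b^{it}=\frac1A\sum_a\frac{\alpha_aa^{-it}}{a-1}\sum_{\psi\,(a)}\overline{\psi(h)}\sum_{n\equiv ac+h\,(q)}F(n)\psi(n)(n-h)^{it}.$$
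For $|t|\le xQ^4$, Mellin inversion gives
$$w(n/x)(n-h)^{it}=x\int_\R w_t(\tau)n^{-1+i(t+\tau)}d\tau,\qquad w_t(\tau)\ll\frac{Q^{10}}{1+\tau^2}.$$
Insert this, and split each of the five factors of $F_0$ into classes modulo $q$. The range $|\tau|>x$ is negligible by trivial bounds, and a translate of a sparse set is sparse. By Minkowski's inequality it therefore suffices to show that
\begin{equation}\label{bv}
\int_{\cT}\Big(\sum_a\frac1a\sum_{\psi\,(a)}|\Gamma_\psi(t)\,H_\psi(t)\,M_\psi(t)|\Big)^2dt\ll Q^{O(1)}(L^{-2C}+P^{-1})
\end{equation}
for sparse $\cT\subset[-x^{1.1},x^{1.1}]$. Here $a$ runs over the primes in $(A,2A]$. The polynomials $\Gamma_\psi,H_\psi,M_\psi$ are the sums of $\psi(n)n^{-1+it}$ against $g1_\cP$, $\kappa$ and $g1_{[x^{0.9},2x]}$ respectively, each restricted to a fixed class modulo $q$. The other two factors have been bounded trivially.

Decompose $M_\psi$ dyadically and apply (HM). Since $x^{0.01}A^3x^{0.55}\ll x^{0.9}$, we get
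$$\int_\cT\sum_a\sum_{\psi\ne\psi_0}|M_\psi|^2dt\ll L^{O(1)},\qquad\int_\cT|M_{\psi_0}|^2dt\ll L^{O(1)}\quad\text{for each }a,$$
where $\psi_0$ is the principal character modulo $a$. The support of $\kappa$ is coprime to $q$, so uniformity gives $H_{\psi_0}\ll L^{-C}+L/A\ll L^{-C}$. This handles the principal characters in \eqref{bv}. For the others, use $H_\psi\ll L$ and Cauchy--Schwarz, together with the bound
$$\sum_a\frac1{a^2}\sum_{\psi\,(a)}|\Gamma_\psi|^2\le\sum_a\frac1a\sum_{p\in\cP}\frac1{p^2}\ll\frac1P,$$
which holds by orthogonality since $a>2P$. This proves \eqref{bv}. Hence \eqref{b2} holds when $C$ is large in terms of $\eta$ and $C_0$ is large.

Finally, $A\sum_b|\beta_b|^2=\sum_{a,b}\alpha_a\beta_bF(ab+h)$. Write $F_0=(g1_\cD)*(g1_\cP)*\delta$, and separate the variables in $w(n/x)$ by Mellin inversion. The sum becomes an absolutely convergent average of expressions
$$\sum_{u\ll x/PZ}\delta(u)u^{i\tau}\sum_{p,d}g(pd)(pd)^{i\tau}(\alpha*\beta)(pdu-h).$$
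By Cauchy--Schwarz and Proposition \ref{var}, each is
$$\ll L^{o(1)}(x/PZ)^{1/2}(xPZ^{4/5})^{1/2}\ll xLZ^{-1/10}\ll xL^{-19}.$$
The left side of the lemma is $A^2\sum|\beta_b|^2$, so we are done.
\end{proof}

\begin{proof}[Proof of Proposition \ref{test}]
Take $w\ge0$ with integral $1$. Complete multiplicativity gives
\begin{equation}\label{pair}
\sum_nF(n)\overline{g(n)}=x\langle\kappa,g\rangle\sum_{d\in\cD}\frac1d\sum_{p\in\cP}\frac1p\sum_{a\in\cA}\frac1a+O(x^{1/2}),
\end{equation}
and the product of the three reciprocal sums is at least $L^{-o(1)}$.

Write $g=g_1+g_2$, where $g_1$ is the restriction of $g$ to the integers with a prime factor in $\cA$. Let $\omega_\cA$ count the prime factors in $\cA$. Ramar\'e's identity
$$g_1(n)=\sum_{ab=n,\ a\in\cA}\frac{g(a)g(b)}{1+\omega_\cA(b)}$$
holds unless $n$ is divisible by the square of a prime in $\cA$. Both sides are bounded by $1$, and there are only $O(x\exp(-L^\eps))$ exceptions up to $3x$. Splitting $\cA$ dyadically, and applying Cauchy--Schwarz and Lemma \ref{bil}, we obtain the first of the bounds
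\begin{equation}\label{off}
\sum_ng_1(n)\overline{F(n+h)}\ll xL^{-8},\qquad\sum_nF(n)\overline{F(n+h)}\ll xL^{-8}\qquad(0<|h|\le L^2).
\end{equation}
The second follows in the same way, because $F_0$ has $g1_\cA$ as a convolution factor. In this case we first replace $w(n/x)$ by $w((n+h)/x)$, with negligible error, and use Lemma \ref{bil} with $w^2$ in place of $w$.

Let $H:=\lfloor L^{2-\eta/2}\rfloor$. For a function $\phi$ on $\N$ put $S\phi(n):=\sum_{j=1}^H\phi(n+j)$, and take norms in $\ell^2([1,2x])$. Since $F$ is supported on multiples of primes in $\cA$, expanding the sums and using \eqref{off} gives
$$\sum_nSg_1(n)\overline{SF(n)}=H\sum_ng(n)\overline{F(n)}+O(x),\qquad\|SF\|^2\ll xHL^{o(1)}.$$
By \eqref{small}, $\|Sg\|^2\ll xL^{2-\eta}$. Put $\rho:=\prod_{a\in\cA}(1-1/a)\asymp L^{\eps-1}$. The upper bound sieve in dimensions one and two gives $\|Sg_2\|^2\ll x(H\rho+H^2\rho^2)$. As $Sg_1=Sg-Sg_2$, Cauchy--Schwarz yields
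$$\frac1x\Big|\sum_ng(n)\overline{F(n)}\Big|\ll L^{o(1)}\big(L^{1-\eta/2}H^{-1/2}+\rho^{1/2}+H^{1/2}\rho\big)\ll L^{-\eta/8}.$$
Comparing this with \eqref{pair} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inv}]
Let $x$ be large and satisfy \eqref{small}. We apply Proposition \ref{test} twice: first to locate a character, and then to measure its distance from $g$.

Let $J_1:=\lceil2C/\eps\rceil$. Fix a smooth $V\colon\R\to[0,1]$, not identically zero, supported on $[1/40J_1,1/20J_1]$. Define $\kappa_1$ on the primes by $\kappa_1(p):=g(p)V(\log p/L)$. Its $J_1$-fold convolution power is admissible, and has inner product $\asymp1$ with $g$. So this power is not uniform. It follows that there is $\psi(n)=\chi(n)n^{it}$, with $\chi$ primitive of conductor at most $L^C$ and $|t|\le x^2$, such that $\kappa_2(p):=\psi(p)V(\log p/L)$ satisfies
$$|\langle\kappa_2,g\rangle|\ge L^{-C/J_1}\ge L^{-\eps/2}.$$
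Let $\chi'$ have modulus at most $L^C$, and let $|t'|\le x^2$. By (PNT), partial summation and the smoothness of $V$, we have $\hat\kappa_2(\chi',t')\ll_BL^{-B}$ for every $B$, unless
\begin{equation}\label{near}
\chi'\text{ is induced by }\overline\chi\quad\text{and}\quad|t+t'|\le L^{-0.99}.
\end{equation}

Now let $p$ range over $L^C<p\le\exp(L^{0.9})$. Define
$$\kappa_3(p):=g(p)-\psi(p),\qquad\kappa_3(1):=-\sum_p\frac{\kappa_3(p)\overline{\psi(p)}}p,$$
and $\kappa_3:=0$ elsewhere. Then $\langle\kappa_3,g\rangle=\sum_p|g(p)-\psi(p)|^2/p$. We always have $\hat\kappa_3\ll\log L$, and under \eqref{near}
$$\hat\kappa_3(\chi',t')=\sum_p\frac{\kappa_3(p)\overline{\psi(p)}}p(p^{i(t+t')}-1)\ll L^{-0.09}.$$
Thus, with $J_2:=\lceil20C\rceil$, the convolution of $\kappa_2$ with $J_2$ copies of $\kappa_3$ is admissible (with $J=J_2+1$) and uniform. Proposition \ref{test} gives $L^{-\eps/2}\langle\kappa_3,g\rangle^{J_2}\le L^{-\eps}$, that is,
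\begin{equation}\label{local}
\sum_{L^C<p\le\exp(L^{0.9})}\frac{|g(p)-\psi(p)|^2}p\le L^{-c'},\qquad c':=\frac\eps{2J_2}.
\end{equation}

It remains to compare different scales. Let $\chi_k,t_k$ be the data obtained when $L=2^k$. By \eqref{local} for $k$ and $k+1$,
$$\sum_{\exp(L^{0.8})<p\le\exp(L^{0.9})}\frac{|\chi_k(p)p^{it_k}-\chi_{k+1}(p)p^{it_{k+1}}|^2}p=o(1).$$
By (PNT) the left side equals
$$2\int_{L^{0.8}}^{L^{0.9}}\big(1-1_{\chi_k=\chi_{k+1}}\cos(u(t_k-t_{k+1}))\big)\frac{du}u+o(1).$$
So for large $k$ we have $\chi_k=\chi_{k+1}$ and $|t_k-t_{k+1}|\le L^{-0.9}$. Hence $\chi_k$ is eventually a fixed character $\chi$, and $t_k=t+O(L^{-0.9})$ for a fixed $t$. Then \eqref{local} gives
$$\sum_{L^C<p\le\exp(L^{1/2})}\frac{|g(p)-\chi(p)p^{it}|^2}p\ll L^{-c'}.$$
Summing over $L=2^k$, we find that the sum over all $p>X$ is $O(X^{-c'/C})$. This gives \eqref{close} with $c=c'/2C$.
\end{proof}

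\section{The Borwein--Choi--Coons obstruction}\label{bccsec}

We now prove Proposition \ref{final}. The aim is to find $\gg\log N$ frequencies at each of which $G$ has a Fourier coefficient of size $\gg1$, as happens in Example \ref{ex}.

Let $\nu$ be given by Lemma \ref{corr}. By Markov's inequality, \eqref{small} fails at $x=\exp(2^k)$ on a set of $\nu$-measure $O(2^{-\eta k})$. By the Borel--Cantelli lemma and Theorem \ref{inv}, almost every $g$ satisfies \eqref{close} for some $\chi_g,t_g$.

The sum in \eqref{close} need not be bounded in $g$, so we first construct a weight in $\cC$ that controls it. Let $\chi$ be primitive and $\tau\in\R$. Average $\overline{\chi(p)}\chi(p')g(p/p')$ over the primes with
$$\frac p{e^\tau X},\ \frac{p'}X\in\Big[1,1+\frac1{\log X}\Big].$$
By \eqref{close} and the prime number theorem in progressions, the average tends to $1_{\chi_g=\chi}e^{i\tau t_g}$ as $X\to\infty$. This shows that $\chi_g,t_g$ are unique and measurable, and that these limits belong to $\cC$.

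Fix $\chi$, of conductor $q$, such that $E:=\{g:\chi_g=\chi\}$ has positive measure. For $g\in E$ put
$$g_0(n):=g(n)n^{-it_g},\qquad\Sigma(g):=\sum_p\frac{|g_0(p)-\chi(p)|^2}{p^{1-c}},\qquad m:=1_E\exp(-t_g^2-\Sigma(g)).$$
We claim that $m\in\cC$. The function $1_Ee^{-t_g^2}$ is a Gaussian average of the functions $1_Ee^{i\tau t_g}$, so it lies in $\cC$. For $p\nmid q$, put $z:=g_0(p)\overline{\chi(p)}$. Then $1_Ez^j\in\cC$ for all $j\in\Z$, and for $\lambda\ge0$,
$$\exp(-\lambda|z-1|^2)=e^{-2\lambda}e^{\lambda z}e^{\lambda\overline z}$$
is a convex combination of the powers $z^j$. The primes $p\mid q$ contribute constant factors in $(0,1)$. Taking the product over $p$ proves the claim. Note that $m>0$ almost everywhere on $E$.

Next we compute the Fourier coefficients of $g_0$. Write $g_0=\chi*u$, where $u$ is multiplicative and $u(p^j)=g_0(p)^{j-1}(g_0(p)-\chi(p))$. With $c_1:=c/4$, Cauchy--Schwarz gives
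$$B(g):=\sum_d\frac{|u(d)|}{d^{1-c_1}}\le\exp\big(O(\Sigma(g)^{1/2})\big).$$
Thus $mB(g)$ and $m|t_g|$ are bounded.

Let $\hat\chi(\theta)$ be the mean value of $\chi(n)e(-n\theta)$. It vanishes unless $q\theta\in\Z$. For $b\in\Z$, primitivity gives $\hat\chi(b/q)=\overline{\chi(b)}\hat\chi(1/q)$, and $\hat\chi(1/q)\ne0$. Put
$$\hat g_0(\theta):=\sum_d\frac{u(d)}d\hat\chi(d\theta).$$
If $q\mid s$ and $s\theta\in\Z$, then $\sum_{n\le X}\chi(n)e(-n\theta)=X\hat\chi(\theta)+O(\min(s,X))$ for all $X>0$. Convolving with $u$, we obtain
\begin{equation}\label{mean}
\sum_{n\le X}g_0(n)e(-n\theta)=X\hat g_0(\theta)+O(B(g)sX^{1-c_1}).
\end{equation}
Moreover,
\begin{equation}\label{nz}
\hat g_0(1/q)=\hat\chi(1/q)\prod_{p\nmid q}\frac{1-1/p}{1-g_0(p)\overline{\chi(p)}/p}\ne0,
\end{equation}
since the product converges absolutely. If $\ell$ is a prime dividing $q$ and $\ell\nmid b$, then only multiples of $\ell^j$ contribute to $\hat g_0(b/q\ell^j)$. As $u(\ell^jd)=g_0(\ell)^ju(d)$, this gives
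\begin{equation}\label{scale}
\hat g_0(b/q\ell^j)=(g_0(\ell)/\ell)^j\,\hat g_0(b/q).
\end{equation}

Let $N$ be large and put $D:=D_f(N)\le\log N$. Let $s\le N^{c_1/4}$ be a multiple of $q$, and let $x\in[N/4,N/2]$ be a multiple of $s$. For $x\le n\le2x$ and $s\theta\in\Z$, define elements of $L^2(\nu)$ by
$$Y(n):=m\,n^{-it_g}G(n),\qquad\hat Y(\theta):=\frac1x\sum_{x<n\le2x}Y(n)e(-n\theta).$$
We have $\|Y(n)\|_2\le D$ and $\|Y(n)-Y(n-1)-mg_0(n)\|_2\ll D/x$. Summation by parts and \eqref{mean} therefore give
\begin{equation}\label{coef}
\big\|(1-e(-\theta))\hat Y(\theta)-m\hat g_0(\theta)\big\|_2\ll sN^{-c_1}.
\end{equation}
If $q=1$, we take $s=1$ and $\theta=0$, and let $N\to\infty$, to contradict \eqref{nz}. So $q$ has a prime factor $\ell$. Choose $s=q\ell^J$ with $J$ as large as possible, so that $J\gg\log N$, and put $\theta_j:=1/q\ell^j$. For $\theta\notin\Z$, \eqref{coef} shows that
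\begin{equation}\label{coef2}
\Big\|\hat Y(\theta)-\frac{m\hat g_0(\theta)}{1-e(-\theta)}\Big\|_2\ll N^{-c_1/2}.
\end{equation}
By \eqref{nz} and \eqref{scale}, $\|\hat Y(\theta_j)\|_2\gg1$ for $0\le j\le J$. Bessel's inequality now gives
$$D^2\ge\sum_{j=0}^J\|\hat Y(\theta_j)\|_2^2\gg\log N ,$$
which is the first assertion of Proposition \ref{final}.

Suppose finally that $f$ takes values in $S^1$. As $m\,n^{-it_g}\in\cC$, Lemma \ref{corr} gives $|IY(n)|\le D$ almost everywhere. Write $y(\theta):=I\hat Y(\theta)$. Since $1_E\overline{g_0(\ell)}^j\in\cC$, it follows from \eqref{contr}, \eqref{scale} and \eqref{coef2} that
\begin{equation}\label{l1}
\|y(\theta_j)\|_1\ge\frac q{2\pi}\|I(m\hat g_0(1/q))\|_1-o(1)\gg1 .
\end{equation}

To add these contributions in $L^1$ we use a Riesz product. Let $k\ge2$ be a large constant, and let $\mathcal J$ be the set of multiples of $k$ in $[1,J]$. For $z_j\in S^1$, the function
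$$\prod_{j\in\mathcal J}\big(1+\operatorname{Re}(z_je(-n\theta_j))\big)$$
is non-negative and has mean $1$ over $x<n\le2x$. So the mean of its product with $IY(n)$ is at most $D$ in absolute value.

Expand the product. The constant term contributes $y(0)$, which is at most $D$ in absolute value. The linear terms contribute
$$\frac12\sum_{j\in\mathcal J}\big(z_jy(\theta_j)+\overline{z_j}y(-\theta_j)\big).$$
At each point of $\Omega$, the $z_j$ can be chosen to make either the real or the imaginary part of this at least $\frac12\sum_j|y(\theta_j)|$, because $|a+\overline b|+|a-\overline b|\ge2|a|$. Hence, pointwise,
\begin{equation}\label{riesz}
\frac12\sum_{j\in\mathcal J}|y(\theta_j)|\le2D+\sum_\theta2^{-n(\theta)}|y(\theta)|,
\end{equation}
where $\theta$ runs over the signed sums of $n(\theta)\ge2$ distinct $\theta_j$ with $j\in\mathcal J$.

Suppose that the least and greatest indices in such a sum are $i$ and $j$. Then $\theta_i/2\le|\theta|\le1/2$, and $\theta=b/q\ell^j$ with $\ell\nmid b$. By \eqref{scale} and \eqref{coef2}, $\|y(\theta)\|_1\ll\ell^{i-j}+N^{-c_1/2}$. For given $i,j$ the weights $2^{-n(\theta)}$ sum to at most $2^{(j-i)/k}$, and altogether they sum to at most $2^{|\mathcal J|}\le N^{c_1/4}$. So the last sum in \eqref{riesz} has integral $O(|\mathcal J|\ell^{-k})+o(1)$, with an implied constant independent of $k$.

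Integrating \eqref{riesz}, using \eqref{l1} and taking $k$ large enough, we conclude that $D\gg|\mathcal J|\gg\log N$. This proves Proposition \ref{final}, and hence Theorems \ref{vec} and \ref{scal}.

\end{document}
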